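# RETRACT RATIONALITY FOR INTERSECTIONS OF TWO QUADRICS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth intersection of two quadrics, of dimension at least two, over a field of characteristic not $2$. We prove that $X$ is retract rational as soon as it is $\mathbb A^1$-connected, and even as soon as it is universally $CH_0$-trivial. The same holds for the varieties of non-maximal linear subspaces of $X$. For all these varieties it follows that retract rationality specializes in smooth families, also in mixed characteristic. Everything is deduced from a lifting theorem for points over semilocal rings.

## Introduction

Let $X$ be a smooth projective variety over a field $k$. If $X$ is retract rational, then it is $\mathbb A^1$-connected. If it is $\mathbb A^1$-connected, then it is universally $CH_0$-trivial (the definitions are recalled in §1). Can these implications be reversed? We prove that both can when $\operatorname{char}k\ne2$ and $X$ is a smooth intersection of two quadrics, or a variety of non-maximal linear subspaces on one. The reason is a lifting property: over a local ring with infinite residue field, whether a point of the closed fibre lifts to a section depends only on its class in $CH_0/2$.

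The question whether $\mathbb A^1$-connectedness implies retract rationality goes back to Asok and Morel [AM]. It is recorded as open in [X1]. The corresponding statement for $R$-equivalence is known for tori, by Colliot-Thélène and Sansuc [C-TS], and for isotropic simply connected almost simple groups, by Gille [Gi]. The second implication cannot be reversed in general, even for rationally connected complex varieties [X2]. We do not settle the question of Asok and Morel for arbitrary varieties.

An intersection of two quadrics containing a line is rational [C-TSS]. For threefolds the converse is due to Hassett and Tschinkel [HT] and to Benoist and Wittenberg [BW]. Rationality of the varieties of linear subspaces is studied by Ji and Suzuki [JS]. For surfaces, our implications can be approached through the rationality of universal torsors, which is proved for Châtelet surfaces in [C-TSS]. That method gives nothing for $X$ of dimension at least three, where the Picard group is $\mathbb Z$. Closest to our arguments are the work of Colliot-Thélène and Coray [C-TC] on points and zero-cycles of conic bundles, and the description of zero-cycles on quadric bundles by spinor norms, due to Colliot-Thélène and Skorobogatov [C-TSk]. We also use Kneser's neighbours [Kn], Saltman's lifting criterion [Sa], and a form of the dictionary between linear subspaces and orthogonal bundles found by Ramanan [Ra].

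In §1 we state the main theorem (Th. 1.1), reduce it to a Lifting Theorem (Th. 1.2) and draw three corollaries. Classical facts on quadratic forms are collected in §2 and §3. The Lifting Theorem is proved in §7. Its ingredients are the Reciprocity Lemma (§4), the Residue Lemma (§5), and the Approximation and Neighbour Lemmas (§6).

## §1. Universally $CH_0$-trivial intersections of two quadrics are retract rational

All rings are noetherian and contain $1/2$. Fix integers $r\ge1$ and $n\ge 2r+3$. A *pencil* over a ring $A$ is a free $A$-module $V$ of rank $n$ with two symmetric bilinear forms $b_0,b_1$. It is *smooth* if the subscheme
$$\Delta=\{\det(t_0b_0+t_1b_1)=0\}\subset\mathbb P^1_A$$
is finite étale over $A$. Let $F=F_r$ be the $A$-scheme of rank $r$ direct summands of $V$ which are totally isotropic for both forms. The summand corresponding to a point $x$ is denoted $U_x$.

Over a field, a pencil is smooth exactly when $X=F_1\subset\mathbb P^{n-1}$ is a smooth complete intersection of two quadrics. Then $F$ is the variety of $(r-1)$-planes on $X$. It is smooth, projective and geometrically integral, of dimension $r(n-2r-1)$ ([Re], [DM]). The inequality $n\ge2r+3$ says that these planes are geometrically non-maximal.

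A $k$-variety is *retract rational* if some dense open subset of it is a retract of an open subset of an affine space. A smooth projective $k$-variety $F$ is *$\mathbb A^1$-connected* if and only if $F(k')$ consists of exactly one $R$-equivalence class for each finitely generated separable extension $k'/k$ [AM, Th. 2.4.3]. It is *universally $CH_0$-trivial* if $\deg:CH_0(F_{k'})\to\mathbb Z$ is bijective for each extension $k'/k$.

**1.1. Theorem (Main).** *Let $F=F_r$ be attached to a smooth pencil over a field $k$ of characteristic not $2$. The following are equivalent:*

1. *$F$ is retract rational;*
2. *$F$ is $\mathbb A^1$-connected;*
3. *$F$ is universally $CH_0$-trivial;*
4. *some $y\in F(k)$ has the same class in $CH_0(F_{k(F)})/2$ as the generic point $\eta\in F(k(F))$.*

### Reduction to a Lifting Theorem

The implications (1) ⇒ (2) ⇒ (3) hold for every smooth projective variety. See [KS, 8.5.1 and 8.6.2] for the first and [C-TP, Prop. 1.4] for the second.

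Assume (3). Then $F$ has a closed point of odd degree. By Springer's theorem the Witt index does not change in extensions of odd degree, so $b_0+tb_1$ has Witt index at least $r$ over $k(t)$. By Amer's theorem ([Am]; see [Br] for $r=1$), this is equivalent to $F(k)\ne\emptyset$. Any $y\in F(k)$ now satisfies (4).

Assume (4). Choose a dense affine open subset $\Omega=\operatorname{Spec}k[z_1,\dots,z_m]/\mathfrak p$ of $F$ and put $A=k[z_1,\dots,z_m]_{\mathfrak p}$. The residue field of $A$ is the infinite field $k(F)$. By Theorem 1.2 below, applied to the constant pencil over $A$, the point $\eta$ lifts to $F(A)$. The lift spreads out to a morphism $\varphi:O\to F$, where $O\subset\mathbb A^m_k$ is open, $\Omega'=O\cap\Omega$ is non-empty and $\varphi|_{\Omega'}$ is the inclusion. Thus $\Omega'$ is a retract of $\varphi^{-1}(\Omega')$, which proves (1). ∎

**1.2. Theorem (Lifting Theorem).** *Let $A$ be a semilocal ring whose residue fields $\kappa_1,\dots,\kappa_s$ at the maximal ideals are infinite. Let $F$ be attached to a smooth pencil over $A$, and let $y\in F(A)$. For each $i$ let $x_i\in F(\kappa_i)$ have the same class in $CH_0(F_{\kappa_i})/2$ as the reduction of $y$. Then there is a point of $F(A)$ which reduces to $x_i$ for every $i$.*

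**1.3. Corollary.** *Let $F$ be attached to a smooth pencil over a discrete valuation ring with fraction field $K$ and residue field $k$. If $F_K$ is retract rational, then so is $F_k$.*

*Proof.* The scheme $F$ is the zero locus of a section of a vector bundle on a Grassmannian, and its fibres are smooth of the expected dimension. So it is smooth and projective over the base. Its local ring at the generic point of $F_k$ is a discrete valuation ring with fraction field $K(F_K)$ and residue field $k(F_k)$. The specialization map on $CH_0$ over this ring [Fu, §20.3] takes the generic point to the generic point, and a $K$-point to a $k$-point. Hence it preserves condition (4). ∎

**1.4. Corollary.** *In the situation of Theorem 1.1, if $F$ becomes retract rational over a finite extension of odd degree, then $F$ is retract rational.*

*Proof.* Let $m$ be the degree. The theorems of Springer and Amer give a point $y\in F(k)$. Pushing forward from the extension gives $m(\eta-y)=0$ in $CH_0(F_{k(F)})$, so (4) holds. ∎

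**1.5. Corollary.** *In the situation of Theorem 1.1, let $k_1,\dots,k_s$ be the completions of $k$ at inequivalent non-trivial absolute values. Let $y\in F(k)$, and let $x_i\in F(k_i)$ have the same class in $CH_0(F_{k_i})/2$ as $y$. Then $(x_i)$ lies in the closure of $F(k)$ in $\prod F(k_i)$.*

*Proof.* The point $x_i$ and its relation to $y$ are defined over a subfield $\kappa_i\subset k_i$ finitely generated over $k$. Choose $p_i\in\mathbb A^m(\kappa_i)$ whose coordinates generate $\kappa_i$, the first coordinates being distinct elements of $k$. Apply Theorem 1.2 to the semilocal ring of $\mathbb A^m_k$ at the images of the $p_i$. We get a rational map $\varphi:\mathbb A^m_k\dashrightarrow F$ with $\varphi(p_i)=x_i$. Now approximate $(p_i)$ by points of $\mathbb A^m(k)$. ∎

## §2. Theorems of Knebusch and Witt

For a symmetric bilinear form $\beta$ we write $q(w)=\beta(w,w)$. If $q(w)$ is a unit, we have the reflection $\tau_w(v)=v-2\beta(v,w)q(w)^{-1}w$. Over a ring, a *reflection* always means one of this kind. A *hyperbolic pair* $(e,f)$ satisfies $q(e)=q(f)=0$ and $\beta(e,f)=1$.

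Let $E\neq0$ be a non-degenerate quadratic space over a field $K$. The spinor norm $\operatorname{sn}:O(E)\to K^*/K^{*2}$ takes $\tau_w$ to $q(w)$. Let $\operatorname{Sn}(E)\subset K^*$ be the group of products of an even number of non-zero values of $q$. It contains $K^{*2}$.

**2.1. Theorem (Knebusch; see [La, VII.5.1]).** *Let $K'/K$ be a finite extension and let $a$ be a non-zero value of $q$ on $E\otimes K'$. Then $N_{K'/K}(a)$ is a product of $[K':K]$ values of $q$ on $E$.*

**2.2. Corollary.** *If $E\otimes K'$ is isotropic, then $N_{K'/K}(K'^*)\subset\operatorname{Sn}(E)$.*

*Proof.* Every $a\in K'^*$ is a value of $q$. Apply the theorem to both factors of $N(a)N(1)$. ∎

**2.3. Lemma (Witt).** *Let $M$ be a unimodular quadratic module over a local ring. Let $(u_i)$ and $(v_i)$ be finite orthogonal families in $M$ such that $q(u_i)=q(v_i)$ is a unit for each $i$. Then a product of reflections takes the first family to the second.*

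*Proof.* Since $q(u_1-v_1)+q(u_1+v_1)=4q(u_1)$, one of the two terms is a unit. So $\tau_{u_1-v_1}$ or $\tau_{v_1}\tau_{u_1+v_1}$ takes $u_1$ to $v_1$. Continue inside $v_1^\perp$. ∎

Using the vectors $e\pm f$, we get the same conclusion for two families of mutually orthogonal hyperbolic pairs of the same size. Hence it also holds for two totally isotropic direct summands of the same rank.

**2.4. Corollary.** *Let $B$ be a semilocal ring and let $I$ be an ideal in its Jacobson radical such that $B/I$ is a product of local rings. Let $M$ be a free unimodular quadratic $B$-module of rank at least $3$ which contains a hyperbolic pair $(e,f)$. Then every hyperbolic pair of $M/IM$ lifts to a hyperbolic pair of $M$.*

*Proof.* Over each local factor of $B/I$, a product of reflections takes the image of $(e,f)$ to the given pair. As the rank is at least $3$, there is also a reflection fixing the image of $(e,f)$. So we may use the same number of reflections over all the factors. We obtain a product of reflections over $B/I$. Lift the defining vectors to $M$ and apply the resulting product to $(e,f)$. ∎

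**2.5. Lemma.** *Let $B$ be $a$-adically complete, where $a\in B$. Let $w,w'$ be vectors of a quadratic $B$-module with $q(w)\in aB$ and $\beta(w,w')=1$. Then $Bw+Bw'$ is spanned by a hyperbolic pair $(e,f)$ with $e\in w+aBw'$.*

*Proof.* By Hensel's lemma, $q(w)+2c+c^2q(w')=0$ has a root $c\in aB$. Put $e=w+cw'$. Then $\beta(e,w')$ is a unit. Put $f'=w'/\beta(e,w')$ and $f=f'-q(f')e/2$. ∎

## §3. Chains of neighbours

In this section $\mathcal O$ is a complete discrete valuation ring, with uniformizer $\pi$, valuation $v$ and fraction field $K$.

**3.1. Definition.** Let $\Lambda$ be a unimodular lattice in a quadratic space $E$ over $K$. If $(e,f)$ is a hyperbolic pair of $\Lambda$, write $\Lambda=(\mathcal Oe\oplus\mathcal Of)\perp\Lambda_0$. The unimodular lattice
$$(\mathcal O\pi^{-1}e\oplus\mathcal O\pi f)\perp\Lambda_0$$
is called a *neighbour* of $\Lambda$. A *chain of length $m$* is a sequence of $m+1$ lattices, each a neighbour of the preceding one.

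Being neighbours is a symmetric relation. It does not change when $\pi$ or the form is multiplied by a unit. If a chain of positive length starts at $\Lambda$, then $\Lambda/\pi\Lambda$ is isotropic.

**3.2. Lemma.** *For $h\in O(E)$, the lattices $\Lambda$ and $h\Lambda$ are joined by a chain whose length is congruent to $v(\operatorname{sn}h)$ modulo $2$.*

*Proof.* It suffices to treat $h=\tau_w$ with $w$ primitive in $\Lambda$. Put $m=v(q(w))$. If $m=0$, then $h\Lambda=\Lambda$. If $m>0$, then Lemma 2.5 gives, after rescaling, a hyperbolic pair of $\Lambda$ with $w=e+cf$ and $v(c)=m$. We have
$$\tau_w(e)=-cf,\qquad \tau_w(f)=-c^{-1}e.\tag{$*$}$$
So $h\Lambda=(\mathcal O\pi^{-m}e\oplus\mathcal O\pi^mf)\perp\Lambda_0$, which is the end of a chain of length $m$. ∎

Let $W$ be a unimodular quadratic $\mathcal O$-module. Let $U,S\subset W$ be totally isotropic direct summands of rank $r$, with bases $(e_i)$ and $(s_j)$. Suppose that $\delta=\det\beta(e_i,s_j)\ne0$. Then $W_K=(U_K\oplus S_K)\perp E$, and $E$ maps isometrically onto both $U_K^\perp/U_K$ and $S_K^\perp/S_K$. In this way $\Lambda_U=U^\perp/U$ and $\Lambda_S=S^\perp/S$ become unimodular lattices in $E$.

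**3.3. Lemma (Parity Lemma).** *The lattices $\Lambda_U$ and $\Lambda_S$ are joined by a chain whose length is congruent to $v(\delta)$ modulo $2$. In particular, $\Lambda_S/\pi\Lambda_S$ is isotropic if $v(\delta)$ is odd.*

*Proof.* Let $(f_i)$ be the basis of $S_K$ dual to $(e_i)$. The isometry $\sigma=\prod\tau_{e_i-f_i}$ exchanges $e_i$ and $f_i$, fixes $E$ pointwise, and has spinor norm $(-2)^r$. By Lemma 2.3 there is a product $\gamma$ of reflections of $W$ with $\gamma S=U$. Put $g=\gamma\sigma$. Then $v(\operatorname{sn}g)$ is even and $gU_K=U_K$.

Since $s_j=\sum_i\beta(e_i,s_j)f_i$, and the $\gamma s_j$ form a basis of $U$, we have $v(\det g|_{U_K})=-v(\delta)$. The isometry $h$ induced by $g$ on $U_K^\perp/U_K=E$ takes $\Lambda_S$ to $\Lambda_U$.

Now $g$ is the product of three isometries: an element of the unipotent radical of the stabilizer of $U_K$, the hyperbolic extension of $g|_{U_K}$ to $U_K\oplus S_K$, and $h$. Their spinor norms are $1$, $\det g|_{U_K}$ and $\operatorname{sn}h$. Thus $v(\operatorname{sn}h)\equiv v(\delta)\pmod 2$, and Lemma 3.2 applies. ∎

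## §4. A Reciprocity Lemma

**4.1. Notation.** Consider a smooth pencil over a ring $A$ as in Theorem 1.2. Since the residue fields are infinite, some point of $\mathbb P^1(A)$ is disjoint from $\Delta$. After a change of coordinates we assume from now on that $b_1$ is unimodular. Put $b=b_0+tb_1$ and define $\theta\in\operatorname{End}V$ by
$$b(u,v)=b_1((t-\theta)u,v).$$
Then $\Delta\subset\mathbb A^1_A$ is given by the monic separable polynomial $d(t)=\det(t-\theta)$. We regard $b$ as a form on $W=V\otimes\mathcal O_{\mathbb P^1_A}$ with values in $\mathcal O(\infty)$. It is unimodular outside $\Delta$. Thus at infinity the unimodular scalar-valued form is $t^{-1}b$.

At a geometric point of $\Delta$, the radical of $b$ is an eigenline of $\theta$. The eigenlines give a $b_1$-orthogonal decomposition of $V$, so $b_1$ does not vanish on this line. Consequently, *no subspace $U_x$ contains it*.

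For the rest of this section $A=\kappa$ is an infinite field and $K=\kappa(t)$. For a closed point $P$ of $\mathbb P^1_\kappa$ we write $v_P$ for the valuation, and $\hat{\mathcal O}_P$, $\hat K_P$ for the completions.

Let $S\subset V_K$ be an $r$-dimensional subspace, totally isotropic for $b$, with a fixed basis $(s_j)$. For a closed point $z$ of $F$, choose a $\kappa(z)$-basis $(u_i)$ of $U_z$ and put
$$\delta_S(z)=\det b(u_i,s_j)\in\kappa(z)(t).$$
This is well defined up to $\kappa(z)^*$. Let $\mathcal S\subset W$ be the subbundle with generic fibre $S$. We say that $S$ is *adapted* to $x\in F(\kappa)$ if $b$ pairs $\mathcal S$ perfectly with $U_x\otimes\mathcal O$ at every point of $\Delta$.

**4.2. Lemma.** *Let $x,y\in F(\kappa)$ and let $Z$ be a finite set of closed points of $F$. There is a subspace $S$ adapted to $x$ and $y$ such that $\delta_S(z)\ne0$ for all $z\in Z$.*

*Proof.* Let $Y$ be the $K$-variety of $r$-dimensional totally isotropic subspaces of $V_K$. It is projective homogeneous under $SO(V_K)$ and has the rational point $U_y\otimes K$. So it is smooth and $K$-rational. By weak approximation, the $K$-points of any dense open subset of $Y$ are dense in $\prod_{P\in\Delta}Y(\hat K_P)$.

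The conditions $\delta_S(z)\ne0$ hold on a dense open subset of $Y$. The condition imposed at $P\in\Delta$ defines an open subset of $Y(\hat K_P)$. It remains to see that this subset is non-empty.

Write $V\otimes\hat{\mathcal O}_P=W_1\perp W_2$, with $W_1$ unimodular of rank $n-1$ and $W_2$ reducing to the radical. By 4.1, the reductions of $U_x$ and $U_y$ project to $r$-dimensional totally isotropic subspaces of $W_1\otimes\kappa(P)$. As $2r<n-1$, the variety of such subspaces is smooth and rational over the infinite field $\kappa(P)$. So one of its rational points pairs perfectly with both projections. Lift this point to $W_1$ by Hensel's lemma. ∎

**4.3. Theorem (Reciprocity Lemma).** *Let $x,y\in F(\kappa)$ have the same class in $CH_0(F)/2$. Then there is a subspace $S$, adapted to $x$ and $y$, such that*
$$\delta_S(x)/\delta_S(y)\in\kappa^*\cdot\operatorname{Sn}(E),\qquad\text{where }E=S^\perp/S.$$

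*Proof.* Write
$$x-y=2\zeta+\sum_\nu (j_\nu)_*\operatorname{div}(f_\nu).$$
Here $\zeta$ is a zero-cycle, $j_\nu:C_\nu\to F$ is a morphism from a regular integral projective curve, and $f_\nu$ is a function with non-zero divisor. Apply Lemma 4.2 to a set $Z$ containing $x$, $y$, the support of $\zeta$, and the images of all zeros and poles of the $f_\nu$. On the cycles supported on $Z$ define a homomorphism
$$\Phi(z)=N_{\kappa(z)(t)/K}\,\delta_S(z)\ \in\ K^*/\kappa^*\operatorname{Sn}(E).$$
The target is killed by $2$. So it is enough to prove that $\Phi(j_*\operatorname{div}f)=1$ for each of our triples $(C,j,f)$.

Let $\mathcal U$ be the pull-back to $C$ of the tautological bundle on $F$. The determinant of the pairing of $\mathcal U$ with $S$ is a section $s$ of $\det\mathcal U^*$ on the regular integral curve $C_K$. It has no zero on the support of $\operatorname{div}f$. Choose a rational section $s_0$ of $\det\mathcal U^*$ on $C$ whose divisor also avoids this support.

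Then $\Phi(j_*\operatorname{div}f)$ is the class of $(s/s_0)(\operatorname{div}f)$. Weil reciprocity holds on every regular projective curve over a field (see [Ro, Prop. 2.2]). On $C_K$ it gives
$$(s/s_0)(\operatorname{div}f)=f(\operatorname{div}s_0)^{-1}\prod_{c}N_{K(c)/K}\big(f(c)\big)^{v_c(s)},$$
where $c$ runs over the zeros of $s$.

The first factor lies in $\kappa^*$. The factors with $v_c(s)$ even are squares. Suppose that $v_c(s)$ is odd. Apply the Parity Lemma over the completed local ring $\mathcal O$ of $C_K$ at $c$, to the unimodular module $V_K\otimes_K\mathcal O$ and its summands $\mathcal U\otimes\mathcal O$ and $S\otimes_K\mathcal O$. It shows that $E\otimes K(c)$ is isotropic. By Corollary 2.2 the factor belonging to $c$ lies in $\operatorname{Sn}(E)$. ∎

## §5. A Residue Lemma

Let $A$ and the pencil be as in 4.1. We now replace points of $F$ by quadratic bundles on $\mathbb P^1$, which are easier to modify.

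Let $L$ be a vector bundle on $\mathbb P^1_A$ with a symmetric form $\beta:L\otimes L\to\mathcal O(\infty)$ which is unimodular outside $\Delta$. The form embeds $L$ in $L^\#=L^*(\infty)$. The quotient $T(L)=L^\#/L$ is supported on $\Delta$, and we view it as an $A[t]$-module. The form extends to $L^\#$, with poles along $\Delta$, and induces a pairing
$$T(L)\times T(L)\to A[t,d^{-1}]/A[t].$$

**5.1. Definition.** A *marked bundle* over $A$ is such a pair $(L,\beta)$ together with an $A[t]$-linear isomorphism $T(L)\to T(W)$ respecting the pairings. Isomorphisms of marked bundles must respect the forms and the markings.

Over $\mathbb A^1_A$ we have $W^\#=(t-\theta)^{-1}V[t]$. So the map $u\mapsto(t-\theta)^{-1}u$ identifies $V$ with $T(W)$. The pairing of $u$ and $u'$ is then represented by
$$b_1\big(u,(t-\theta)^{-1}u'\big)=b_1(u,u')\,t^{-1}-b_0(u,u')\,t^{-2}+\cdots\in A((t^{-1})).\tag{$**$}$$
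For a marked bundle $L$ we obtain a linear map, compatible with base change,
$$\rho_L:H^0\big(\mathbb P^1_A,L^\#(-2\infty)\big)\to T(L)\cong T(W)=V.$$

**5.2. Construction.** Let $\mathcal S\subset W$ be a totally isotropic subbundle such that $W\to\mathcal S^*(\infty)$ is surjective. Put $L_{\mathcal S}=\mathcal S^\perp/\mathcal S$. Locally $W=(\mathcal S\oplus\mathcal S')\perp W_0$, where the first summand is unimodular and $W_0\cong L_{\mathcal S}$.

Let $M=(W/\mathcal S)^*(\infty)$ be the annihilator of $\mathcal S$ in $W^\#$. Locally $M=\mathcal S\oplus W_0^\#$. Hence $L_{\mathcal S}^\#=M/\mathcal S$, and the inclusion $M\subset W^\#$ induces a marking of $L_{\mathcal S}$. This is the usual hyperbolic reduction; compare [Ku].

By 4.1 the construction applies to $\mathcal S=U_x\otimes\mathcal O$ for $x\in F(A)$. We denote the result by $L_x$. Its rank is $n-2r\ge3$.

**5.3. Lemma (Residue Lemma).**

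1. *For every marked bundle $L$, the image of $\rho_L$ is totally isotropic for $b_0$ and $b_1$.*
2. *For $x\in F(A)$, the image of $\rho_{L_x}$ contains $U_x$, and $H^1(\mathbb P^1_A,L_x^\#(-2\infty))=0$.*

*Proof.* (1) Let $\xi,\xi'$ be sections with images $u,u'$. The function $\beta(\xi,\xi')\in A[t,d^{-1}]$ has its expansion at infinity in $t^{-3}A[[t^{-1}]]$. It differs from $(**)$ by a polynomial, since the marking respects the pairings. Both functions vanish at infinity, so the polynomial is zero. Comparing the coefficients of $t^{-1}$ and $t^{-2}$ gives $b_1(u,u')=b_0(u,u')=0$.

(2) For $u\in U_x$ put $\xi=(t-\theta)^{-1}u$. For $u'\in U_x$ we have $b(\xi,u')=b_1(u,u')=0$, so $\xi$ is a section of $M$. At infinity $\xi-t^{-1}u$ vanishes to order two. Thus the class of $\xi$ is a section of $L_x^\#(-2\infty)$, and $\rho_{L_x}$ takes it to $u$. Finally, $L_x^\#(-2\infty)$ is a quotient of $M(-2\infty)\cong\mathcal O(-1)^{n-r}$, so its $H^1$ vanishes. ∎

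**5.4. Corollary.** *Let $x_i\in F(\kappa_i)$. Suppose that there is a marked bundle $L$ over $A$ with $L\otimes\kappa_i\cong L_{x_i}$ for all $i$. Then the $x_i$ are the reductions of a point of $F(A)$.*

*Proof.* The bundle $L^\#(-2\infty)$ has no $H^1$ on the closed fibres. By cohomology and base change, any family of its sections on the closed fibres lifts to a section over $A$. By 5.3(2) we can therefore find $u_1,\dots,u_r$ in the image of $\rho_L$ which reduce to a basis of $U_{x_i}$ for each $i$. They span a direct summand of $V$ of rank $r$. By 5.3(1) this summand is a point of $F(A)$. ∎

## §6. Two lemmas

**6.1. Lemma (Approximation Lemma).** *Let $L$ be a marked bundle of rank at least $3$ over a field $\kappa$, with generic fibre $E$. Let $g\in\operatorname{Sn}(E)$ satisfy $v_P(g)=0$ for all $P\in\Delta$. Then there is an $h\in SO(E)$ with spinor norm $g$ which, for each $P\in\Delta$, maps $L_P$ onto itself and acts trivially on $T(L)_P$.*

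*Proof.* Write $g=q(w_1)\cdots q(w_{2m})$ with $w_i\in E$ and $m\ge1$. For $P\in\Delta$ let $\Gamma_P$ be the group of isometries of $\Lambda=L\otimes\hat{\mathcal O}_P$ which act trivially on $\Lambda^\#/\Lambda$. It is open in $O(E\otimes\hat K_P)$.

The affine quadric $q(w)=q(w_i)$ is smooth and rational over $K=\kappa(t)$, so it satisfies weak approximation. It is therefore enough to find, for each $P\in\Delta$, vectors $w_{i,P}\in E\otimes\hat K_P$ with
$$q(w_{i,P})=q(w_i),\qquad \tau_{w_{1,P}}\cdots\tau_{w_{2m,P}}\in\Gamma_P.$$
Let $\pi$ be a uniformizer at $P$. The module $\Lambda^\#/\Lambda\cong T(W)_P$ has length one. So $\Lambda=\Lambda_1\perp\hat{\mathcal O}_Pu$, with $\Lambda_1$ unimodular and $v_P(q(u))=1$.

Suppose first that $\Lambda_1/\pi\Lambda_1$ is isotropic. By Lemma 2.5, $\Lambda_1$ contains a hyperbolic pair $(e,f)$. Put $c_i=q(w_i)/2$ and, for an integer $j$,
$$w_{1,P}=\pi^je+\pi^{-j}c_1f,\qquad w_{i,P}=e+c_if\quad(i\ge2).$$
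By $(*)$, the product of the reflections is the identity on the orthogonal complement of $e$ and $f$. It multiplies $e$ by $\alpha$ and $f$ by $\alpha^{-1}$, where
$$\alpha=\pi^{2j}c_1^{-1}c_2c_3^{-1}\cdots c_{2m}.$$
Since $\sum v_P(c_i)=0$, we can choose $j$ so that $\alpha$ is a unit. The product then lies in $\Gamma_P$.

Suppose now that $\Lambda_1/\pi\Lambda_1$ is anisotropic. Take $w_{i,P}=w_i$. Let $w$ be a multiple of $w_i$ which is primitive in $\Lambda$, and write $w=w'+cu$ with $w'\in\Lambda_1$. There are two cases.

- If $w'\notin\pi\Lambda_1$, then $q(w)$ is a unit and $\tau_w\in\Gamma_P$.
- If $w'\in\pi\Lambda_1$, then $c$ is a unit, $v_P(q(w))=1$, and $\pi^{-1}w$ generates $\Lambda^\#/\Lambda$. So $\tau_w$ preserves $\Lambda$ and acts on $\Lambda^\#/\Lambda$ by $-1$.

The second case occurs for an even number of indices $i$, because $v_P(g)=0$. So the product again lies in $\Gamma_P$. ∎

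The next lemma is the heart of the proof. A single passage to a neighbour on a closed fibre can be lifted only at the cost of unwanted modifications at other points. In two steps the unwanted modifications can be made to cancel.

**6.2. Lemma (Neighbour Lemma).** *Let $A$ be as in Theorem 1.2 and let $L$ be a marked bundle of rank at least $3$ over $A$. Let $\kappa$ be one of the fields $\kappa_i$, and let $P$ be a closed point of $\mathbb P^1_\kappa$ outside $\Delta$. Let $L''$ be obtained from $L\otimes\kappa$ by replacing its completed stalk $\Lambda$ at $P$ with the end of a chain $\Lambda,\Lambda',\Lambda''$. Then there is a marked bundle over $A$ whose fibre over $\kappa$ is $L''$ and whose other closed fibres are those of $L$.*

*Proof.* Let $(e_P,f_P)$ and $(e'_P,f'_P)$ be the hyperbolic pairs of $\Lambda$ and $\Lambda'$ which define the chain. Let $\pi$ be a uniformizer at $P$.

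*Step 1: a divisor through $P$.* For large $m$ there is a section $w$ of $L(m)$ such that

- $w$ vanishes nowhere on the closed fibres;
- $q(w)$ vanishes at no closed point of $\Delta$;
- $q(w)$ has a simple zero at $P$ on $\mathbb P^1_\kappa$.

Indeed, for large $m$ sections on the closed fibres lift, so we may work on each of these fibres separately. At every point of $\Delta$ prescribe a value of $w$ with $q(w)\ne0$. At $P$ prescribe $w\equiv e_P+\pi f_P \pmod{\pi^2}$, in a local trivialization of $\mathcal O(m)$. For large $m$ these conditions define a non-empty affine space of sections. In it, vanishing at any other given geometric point has codimension $\operatorname{rk}L\ge2$. The residue fields are infinite, so there is a member which vanishes nowhere.

Let $D$ be the zero scheme of the section $q(w)$ of $\mathcal O(2m+1)$. It is a Cartier divisor, finite and flat over $A$, and disjoint from $\Delta$. Let $B$ be the completion along $D$ of the semilocal ring of $\mathbb P^1_A$ at the closed points of $D$. Let $a\in B$ be an equation of $D$, and trivialize $\mathcal O(\infty)$ over $B$. Then $L_B$ is a free unimodular quadratic module. The vector $w$ is unimodular and $q(w)\in aB$. By Lemma 2.5, $L_B$ contains a hyperbolic pair.

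Let $\mathfrak r$ be the Jacobson radical of $A$. Then $\mathfrak rB$ lies in the Jacobson radical of $B$, and
$$B/\mathfrak rB=\hat{\mathcal O}_P\times\prod_Q\hat{\mathcal O}_Q,$$
where $Q$ runs over the other points of $D$ on the closed fibres. The image of $a$ in $\hat{\mathcal O}_P$ is a uniformizer.

*Step 2: modification along $D$.* Let $(e,f)$ be any hyperbolic pair of $L_B$, with orthogonal complement $L_0$. The module
$$(Ba^{-1}e\oplus Baf)\perp L_0$$
lies between $aL_B$ and $a^{-1}L_B$. So it defines a coherent sheaf $L[e,f]$ between $L(-D)$ and $L(D)$. By faithful flatness of completion, this sheaf is a vector bundle and its form is unimodular along $D$. It equals $L$ outside $D$, so it inherits a marking. Its completed stalks on the closed fibres are given by the same formula. Its completion along $D$ again contains a hyperbolic pair, namely $(af,a^{-1}e)$.

*Step 3: cancellation.* By Corollary 2.4 there is a hyperbolic pair $(e,f)$ of $L_B$ whose image at $P$ is $(e_P,f_P)$. Denote its image at $Q$ by $(e_Q,f_Q)$. The bundle $L_1=L[e,f]$ has completed stalk $\Lambda'$ at $P$.

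By Corollary 2.4 again, $(L_1)_B$ has a hyperbolic pair $(e',f')$ whose image at $P$ is $(e'_P,f'_P)$ and whose image at every $Q$ is $(af_Q,a^{-1}e_Q)$. Put $L_2=L_1[e',f']$. Its completed stalk at $P$ is $\Lambda''$. At $Q$ the vectors $a^{-1}e'$ and $af'$ become $f_Q$ and $e_Q$, so the stalk of the closed fibre of $L$ is restored. Thus $L_2$ is the required bundle. ∎

## §7. Proof of the Lifting Theorem

*Proof of Theorem 1.2.* Normalize the pencil as in 4.1. We first work on one closed fibre. Fix $i$, and write $\kappa=\kappa_i$, $x=x_i$, and $\bar y$ for the image of $y$ in $F(\kappa)$.

**Claim.** *The marked bundle $L_x$ is isomorphic to one obtained from $L_{\bar y}$ by changing finitely many completed stalks outside $\Delta$, each along a chain of even length.*

Take $S$ from the Reciprocity Lemma. After rescaling a basis of $U_x$, we have
$$g=\delta_S(x)/\delta_S(\bar y)\in\operatorname{Sn}(E),\qquad E=S^\perp/S.$$
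Since $S$ is adapted to $x$, Construction 5.2 applies to $\mathcal S$. It gives a marked bundle $L_{\mathcal S}$ with generic fibre $E$.

Let $z$ be $x$ or $\bar y$. The orthogonal complement of $(U_z\otimes K)\oplus S$ in $V_K$, where $K=\kappa(t)$, maps isometrically onto the generic fibres of both $L_z$ and $L_{\mathcal S}$. We use this to regard $E$ as the generic fibre of all three bundles.

For a closed point $P$ of $\mathbb P^1_\kappa$, let $\delta_{z,P}$ be the determinant of the pairing of $U_z\otimes\mathcal O_P$ with $\mathcal S_P$. It is computed with an $\mathcal O_P$-basis of $\mathcal S_P$ and a local generator of $\mathcal O(\infty)$. It differs from $\delta_S(z)$ by a factor independent of $z$. Therefore
$$v_P(g)=v_P(\delta_{x,P})-v_P(\delta_{\bar y,P}).$$

Let $P\in\Delta$. Both determinants are units, so $v_P(g)=0$. Moreover
$$W_P=\big((U_z\otimes\mathcal O_P)\oplus\mathcal S_P\big)\perp W_0.$$
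The stalks of $L_z$ and $L_{\mathcal S}$ are both identified with $W_0$, and both markings are the identification $W_0^\#/W_0=T(W)_P$. Thus $L_x$, $L_{\bar y}$ and $L_{\mathcal S}$ coincide along $\Delta$, together with their markings.

Let $P\notin\Delta$. Apply the Parity Lemma to $(U_x,\mathcal S)$ and to $(U_{\bar y},\mathcal S)$. It shows that the completed stalks of $L_{\bar y}$ and $L_x$ at $P$ are joined by a chain of length congruent to $v_P(g)$ modulo $2$.

Now take $h\in SO(E)$ from the Approximation Lemma, applied to $L_{\mathcal S}$ and $g$. The bundle $hL_x$ coincides with $L_{\bar y}$ along $\Delta$, and we give it the marking of $L_{\bar y}$. Since $h$ acts trivially on $T(L_{\mathcal S})$, the map $h:L_x\to hL_x$ is an isomorphism of marked bundles.

For $P\notin\Delta$, Lemma 3.2 joins the completed stalks of $L_x$ and $hL_x$ by a chain of length congruent to $v_P(g)$. This includes $P=\infty$, because rescaling the form does not change the spinor norm on $SO(E)$. Putting the two chains together, we join the completed stalks of $L_{\bar y}$ and $hL_x$ at $P$ by a chain of even length. These stalks are equal for all but finitely many $P$. The Claim follows.

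Finally, start with the marked bundle $L_y$ over $A$. Cut the chains given by the Claim, for $i=1,\dots,s$, into pieces of length two. Apply the Neighbour Lemma to these pieces one after another. After finitely many steps we have a marked bundle $L$ over $A$ with $L\otimes\kappa_i\cong L_{x_i}$ for every $i$. By Corollary 5.4 the points $x_i$ are the reductions of a point of $F(A)$. Theorem 1.2 is proved, and with it Theorem 1.1. ∎

*Remark.* The hypothesis on Chow groups entered only through the conclusion of Theorem 4.3. So, for $y\in F(k)$, the conditions of Theorem 1.1 are also equivalent to a single spinor norm condition over $k(F)(t)$: one has $\delta_S(\eta)/\delta_S(y)\in k(F)^*\operatorname{Sn}(S^\perp/S)$ for some $S$ adapted to $\eta$ and $y$.
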